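\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{framed}
\usepackage[round]{natbib}
\usepackage{hyperref}
\allowdisplaybreaks

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\newcommand{\kcut}{k_{\rm cut}}
\newcommand{\kone}{k_{\ell_1}}
\newcommand{\Id}{{\rm Id}}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Tail-dependence, minimal Tawn-Molchanov models,\\ and dimension reduction in $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
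\parindent0cm
\parskip0.4em
\maketitle

\begin{abstract}
The bivariate tail-dependence coefficients of a $p$-dimensional random vector can be reproduced by a max-stable factor model with $O(p^2)$ factors, and in general no smaller order suffices. We ask how many factors are needed if a relative error $\eps$ in the spectral distance is allowed. In metric terms this is the problem of near-isometric dimension reduction in $\ell_1$, for which Newman and Rabinovich proved the upper bound $O(p/\eps^2)$.

We show that for Tawn-Molchanov models the answer is $\min\{p^2,p/\eps\}$, up to universal constants, for all $p$ and $\eps$. Equivalently, every $\ell_1$-metric on $p$ points is within a factor $1\pm\eps$ of a combination of $O(p/\eps)$ cuts, and this is optimal. For general max-linear models, that is, for embeddings into $\ell_1^k$, the same order is optimal whenever $\eps\le c/\log p$. For larger $\eps$ we prove the lower bound $p^{1-O(\eps\log(1/\eps))}/\eps$, which improves the bound $p^{1-O(1/\log(1/\eps))}$ of Andoni, Charikar, Neiman and Nguyen.

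The upper bound holds for any sum of variograms. As an application, the variogram of a totally positive H\"usler-Reiss model is matched within $1\pm\eps$ on a subgraph with $O(p/\eps)$ edges. This gives effective resistance sparsifiers of optimal size.
\end{abstract}

\section{Introduction}\label{sec:intro}

A river network, a portfolio or a power grid may have thousands of components, while only a few extreme episodes have ever been recorded. Models for the joint extremes of such a vector $X=(X_i)_{1\le i\le p}$ must therefore be parsimonious; see \cite{EI21} for a survey. They are usually fitted to, or checked against, the bivariate tail-dependence coefficients. For standard $1$-Fr\'echet marginals these are
$$
\lambda_X(i,j)=\lim_{u\to\infty}\P[X_i>u\mid X_j>u],\qquad i,j\in[p]:=\{1,\dots,p\}.
$$
The simplest models explain all extremes by $k$ independent shocks,
\begin{equation}\label{e:maxlin}
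X_i=\bigvee_{t=1}^k a_{it}Z_t,\qquad a_{it}\ge0,
\end{equation}
where the $Z_t$ are standard $1$-Fr\'echet. This is a \emph{max-linear model} with $k$ factors. It is a \emph{Tawn-Molchanov model}, or TM-model, if each shock hits some set of components with equal strength and misses the others. Every matrix of tail-dependence coefficients comes from a TM-model \citep{ST02,FSS17}. The subject of this paper is how small $k$ can be.

\cite{JNS23} showed that this is a question about finite metric spaces. The \emph{spectral distance} $d_X=2(1-\lambda_X)$ is $\ell_1$-embeddable, and up to scale every $\ell_1$-embeddable metric arises in this way. The factors of a TM-model are the cuts in a cut-decomposition of $d_X$. They used this correspondence to prove that recognizing tail-dependence matrices is NP-complete, and in their Section 4.2 they proposed the study of TM-models with the fewest factors. In the same way, the factors in \eqref{e:maxlin} are the coordinates of an embedding into $\ell_1^k=(\R^k,\|\cdot\|_{\ell_1})$.

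An exact representation needs at most $\binom p2$ cuts, and order $p^2$ coordinates can be necessary \citep{Ball90}. Since the coefficients are estimated, it is natural to allow an error. Let $\kcut(p,\eps)$ and $\kone(p,\eps)$ be the numbers of cuts and of coordinates needed, in the worst case, to match all distances within a factor $1\pm\eps$. Determining $\kone(p,\eps)$ is Open Problem 5 in \cite{Lin02}. It asks for the $\ell_1$ analogue of the Johnson-Lindenstrauss lemma, whose sharp form is now known \citep{LN17,Jain26}.

For fixed $\eps$, the results of \cite{Sch87} and \cite{Tal90} give $O(p\log p)$ coordinates. \cite{NR13} deduced from the sparsification theorem of \cite{BSS12} that
$$
\kone(p,\eps)\le\kcut(p,\eps)\le Cp/\eps^2 .
$$
Linear size, again with a factor $\eps^{-2}$, has recently been reached for entire subspaces of $L^1$ by \cite{RR26}. In the other direction, \cite{BC05} showed that a power of $p$ is necessary. \cite{ACNN11} raised the lower bound to $p^{1-O(1/\log(1/\eps))}$, and \cite{Reg13} gave an entropy proof of both results. None of these lower bounds exceeds $p$, so they leave open whether the factor $\eps^{-2}$ is needed. We refer to \cite{Naor18} for the wider context, and to \cite{OAI26} for the different behavior of $L^q$ with $q>1$.

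We show that the correct factor is $\eps^{-1}$. Write $\asymp$ for equality up to universal constants. Our main result (Theorem \ref{t:main}) states that
\begin{align*}
\kcut(p,\eps)&\asymp\min\{p^2,\,p/\eps\}\qquad\mbox{for all }0<\eps\le1/2,\\
\kone(p,\eps)&\asymp\min\{p^2,\,p/\eps\}\qquad\mbox{for all }0<\eps\le c/\log p .
\end{align*}
For instance, accuracy $\eps=p^{-1/2}$ requires exactly order $p^{3/2}$ coordinates, where the bound $p/\eps^2$ is no better than an exact representation. For larger $\eps$ we prove $\kone(p,\eps)\ge c\,p^{1-O(\eps\log(1/\eps))}/\eps$, but in that range we do not determine the order of $\kone$.

For extremes the result reads as follows. Given any tail-dependence matrix, some TM-model $X^*$ with standard marginals and $O(p/\eps)$ factors satisfies
\begin{equation}\label{e:lambda-approx}
|\lambda_{X^*}(i,j)-\lambda_X(i,j)|\le\eps\,(1-\lambda_X(i,j)),\qquad i,j\in[p],
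\end{equation}
and no smaller order suffices in general.

The upper bound rests on two steps. We first show that all $\binom p2$ directions determined by $p$ points lie in the absolutely convex hull of vectors whose squared lengths add up to $O(p)$. The proof adapts the sampling hierarchy of \cite{TZ05}. It then suffices to control the entries of one Gram matrix, which is a vector balancing problem of Koml\'os type. Partial colorings solve such problems without logarithmic loss \citep{Spe85}. The scheme of sparsifying by repeated partial colorings is due to \cite{RR20}. A dependence $\eps^{-1}$, with extra logarithmic factors, was found earlier for sketches of graph Laplacians that answer a limited number of queries \citep{ACKQWZ16,CGPSSW18}.

The lower bound can be read as a stable form of rigidity. It combines a robust relative of the example of \cite{Ball90} with the recursive four-cycles of \cite{BC05} and a decoding argument in the spirit of \cite{Reg13}. We recurse on only one side of each four-cycle. This keeps the number of points proportional to the length of the recursion's final path, and it is the source of the better exponent.

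\emph{Outline.} Section \ref{sec:prelim} recalls the link between factor models and metrics and states the main theorem. Section \ref{sec:upper} proves the upper bound, for arbitrary sums of variograms, and Section \ref{sec:lower} proves the lower bounds. Section \ref{sec:HR} applies the method to H\"usler-Reiss graphical models. Appendix \ref{sec:app} contains some auxiliary estimates.

\section{Max-stability, factor models, and spectral distance}\label{sec:prelim}

Throughout, $c$ and $C$ denote positive universal constants whose values may change.

\subsection{Tawn-Molchanov models and cuts}

A random vector $X$ is \emph{simple max-stable} if
$$
\P[X_i\le x_i,\ i\in[p]]=\exp\Big\{-\int\max_{i\in[p]}\frac{f_i}{x_i}\,d\nu\Big\},\qquad x_i>0,
$$
for some measure $\nu$ and non-negative $f_i\in L^1(\nu)$. For non-empty $K,L\subset[p]$, its extremal and tail-dependence coefficients are
$$
\theta_X(K)=\int\max_{i\in K}f_i\,d\nu,\qquad \lambda_X(L)=\int\min_{i\in L}f_i\,d\nu .
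$$
The marginal $X_i$ is $1$-Fr\'echet with scale $\lambda_X(i)$, and it is \emph{standard} if $\lambda_X(i)=1$. The spectral distance is
$$
d_X(i,j)=\lambda_X(i)+\lambda_X(j)-2\lambda_X(i,j)=\|f_i-f_j\|_{L^1}.
$$
For the model \eqref{e:maxlin} it equals $\sum_t|a_{it}-a_{jt}|$, so it embeds isometrically into $\ell_1^k$.

\begin{definition}
Let $\beta(J)\ge0$ for $\emptyset\ne J\subset[p]$, and let the $Z_J$ be independent standard $1$-Fr\'echet variables. The TM-model with coefficients $\beta$ is $\bigvee_J\beta(J)1_JZ_J$. Its \emph{factors} are the sets $J$ with $\beta(J)>0$. The \emph{cut semi-metric} of $J$ is $\delta_J(i,j)=|1_J(i)-1_J(j)|$.
\end{definition}

We use the following facts; see Sections 3 and 4 of \cite{JNS23} and Chapter 4 of \cite{DL97}.

\begin{prop}\label{p:known}\phantom{x}
\begin{itemize}
\item[(i)] The TM-model with coefficients $\beta$ satisfies
\begin{equation}\label{e:beta}
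\lambda(L)=\sum_{J\supset L}\beta(J),\qquad\theta(K)=\sum_{J\cap K\ne\emptyset}\beta(J),\qquad d=\sum_J\beta(J)\delta_J .
\end{equation}
For every simple max-stable $X$, there is a TM-model with the same $\lambda$, $\theta$ and $d$.
\item[(ii)] A semi-metric on $[p]$ is $\ell_1$-embeddable if and only if it is a non-negative combination of cut semi-metrics. This holds if and only if a positive multiple of it is the spectral distance of a simple max-stable vector with standard marginals.
\end{itemize}
\end{prop}

\subsection{The size of minimal models}

\begin{definition}
Let $0<\eps\le1/2$. We call $d'$ an \emph{$\eps$-approximation} of $d:[p]^2\to[0,\infty)$ if
$$
|d'(i,j)-d(i,j)|\le\eps\,d(i,j),\qquad i,j\in[p].
$$
Let $\kcut(p,\eps)$ be the least $k$ such that every $\ell_1$-embeddable semi-metric on $[p]$ has an $\eps$-approximation which is a non-negative combination of $k$ cut semi-metrics. Define $\kone(p,\eps)$ in the same way, with approximations that embed isometrically into $\ell_1^k$.
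\end{definition}

Clearly $\kone\le\kcut$. Up to a constant factor in $\eps$, an $\eps$-approximation is the same as an embedding with distortion $1+\eps$. Let $H(x)=-x\log_2x-(1-x)\log_2(1-x)$ be the binary entropy.

\begin{theorem}\label{t:main}
Let $p\ge2$, $0<\eps\le1/2$ and $M=\min\{p^2,p/\eps\}$.
\begin{itemize}
\item[(i)] We have $cM\le\kcut(p,\eps)\le CM$.
\item[(ii)] If $\eps\le1/(70\log_2p)$, then $cM\le\kone(p,\eps)\le CM$.
\item[(iii)] If $\eps\le1/70$, then $c\,p^{-H(12\eps)}M\le\kone(p,\eps)\le CM$.
\end{itemize}
\end{theorem}

The proof is completed in Section \ref{sec:proof-main}.

\begin{remark}
By Proposition \ref{p:known}(ii), the lower bounds hold for tail-dependence matrices with unit diagonal. Part (i) applies to TM-models, and parts (ii) and (iii) apply to all max-linear models, whatever their marginals. The upper bound can be achieved without changing the marginals (Corollary \ref{c:TM}).
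\end{remark}

\section{Sparse models via partial colorings}\label{sec:upper}

A function $\Gamma$ on $[p]^2$ is a \emph{variogram} if $\Gamma(i,j)=\|y_i-y_j\|^2$ for some points $y_i$ in a Euclidean space. Cut semi-metrics are variograms, since $\delta_J(i,j)=(1_J(i)-1_J(j))^2$. In this section we show that any sum of variograms can be reduced to $O(p/\eps)$ of its terms. We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_{\rm op}$ for the operator norm.

\subsection{Dictionaries for the directions of a point set}

\begin{definition}
Let $T$ be a finite subset of a Euclidean space. A finite family of vectors $(b_a)$ is a \emph{dictionary} for $T$ if for all $x,y\in T$ one can write
$$
x-y=\sum_ac_ab_a\qquad\mbox{with}\qquad\sum_a|c_a|\le\|x-y\|.
$$
Its \emph{cost} is $\sum_a\|b_a\|^2$.
\end{definition}

The normalized differences form a dictionary with cost of order $|T|^2$. A linear cost is possible if a few of the vectors are allowed to be long.

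\begin{lemma}\label{l:dictionary}
Every finite set $T$ has a dictionary of cost at most $A|T|$, where $A=2400$.
\end{lemma}

\begin{proof}
For $U\subset T$, let $\cost(U)<\infty$ be the infimum of the costs of dictionaries for $U$. Choose a non-empty $U\subset T$ which maximizes $A^*:=\cost(U)/|U|$. It suffices to show $A^*\le2304$.

Let $S$ contain each point of $U$ independently with probability $1/72$. For each $x\in U$, fix a list of the points of $U$ by increasing distance from $x$, starting with $x$. Let $\pi(x)$ be the first point of $S$ in this list, and let $N(x)$ consist of the points up to and including $\pi(x)$. If $S=\emptyset$, put $N(x)=U$. Then $\E|N(x)|\le72$.

Take any dictionary for $S$, multiply its vectors by $6$, and add the vectors
$$
4\,\frac{x-y}{\|x-y\|},\qquad x\in U,\ y\in N(x)\setminus\{x\}.
$$
We claim that the result is a dictionary for $U$. If $y\in N(x)$ or $x\in N(y)$, one added vector represents $x-y$. Otherwise $S\ne\emptyset$, and both $\|x-\pi(x)\|$ and $\|y-\pi(y)\|$ are at most $\|x-y\|$. Hence $\|\pi(x)-\pi(y)\|\le3\|x-y\|$, and the identity
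$$
x-y=(x-\pi(x))+(\pi(x)-\pi(y))+(\pi(y)-y)
$$
gives a representation with $\sum_a|c_a|\le(\frac14+\frac36+\frac14)\|x-y\|$. This proves the claim.

Since $\cost(S)\le A^*|S|$, every realization of $S$ satisfies
$$
A^*|U|=\cost(U)\le16\sum_{x\in U}|N(x)|+36A^*|S| .
$$
Taking expectations gives $A^*\le1152+A^*/2$.
\end{proof}

\subsection{Removing a fixed fraction of the terms}

Let $G$ be a standard Gaussian vector in $\R^n$. We need two known results on closed convex sets $\mathcal K\subset\R^n$ with $\mathcal K=-\mathcal K$. The first is the inequality of \cite{Kha67} and \cite{Sid67}: for all $q\in\R^n$ and $\eta>0$,
\begin{equation}\label{e:sidak}
\P[G\in\mathcal K,\ |\langle G,q\rangle|\le\eta]\ge\P[G\in\mathcal K]\,\P[|\langle G,q\rangle|\le\eta].
\end{equation}
The second is a special case of the partial coloring theorem of \cite{RR23}.

\begin{prop}\label{p:coloring}
For every $\alpha>0$ there is a constant $C(\alpha)\ge1$ with the following property. Let $\mathcal K\subset\R^n$ be closed, convex and symmetric with $\P[G\in\mathcal K]\ge e^{-\alpha n}$, and let $V\subset\R^n$ be a subspace of dimension at least $3n/4$. Then some $s\in(C(\alpha)\mathcal K)\cap V\cap[-1,1]^n$ has at least $n/2$ coordinates in $\{-1,1\}$.
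\end{prop}

The next lemma is the main step. Its point is that the error in (b) is of order $p/m$, the square of the error in (c). Part (c) is used only in Section \ref{sec:HR}.

\begin{lemma}\label{l:thin}
There is a universal constant $C_0\ge1$ such that the following holds for $m\ge16p$. Let $\Gamma_1,\dots,\Gamma_m$ be variograms on $[p]$ with sum $\Gamma$. Let $u_1,\dots,u_m\in\R^{2p}$, and let $v_1,\dots,v_m\in\R^p$ satisfy $\|\sum_tv_tv_t^\top\|_{\rm op}\le1$. Then there is $s\in[-1,1]^m$, with at least $m/8$ coordinates equal to $-1$, such that
\begin{itemize}
\item[(a)] $\sum_ts_tu_t=0$;
\item[(b)] $|\sum_ts_t\Gamma_t(i,j)|\le C_0\,(p/m)\,\Gamma(i,j)$ for all $i,j\in[p]$;
\item[(c)] $\|\sum_ts_tv_tv_t^\top\|_{\rm op}\le C_0\sqrt{p/m}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Gamma_t(i,j)=\|y_i^t-y_j^t\|^2$ with $y_i^t$ in a Euclidean space $\mathcal H_t$. The points $y_i=(y_i^t)_{t\le m}$ of the orthogonal sum $\bigoplus_t\mathcal H_t$ satisfy $\Gamma(i,j)=\|y_i-y_j\|^2$. By Lemma \ref{l:dictionary} they have a dictionary $b_a=(b_a^t)_{t\le m}$ of cost at most $Ap$. Put
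$$
\tau_t=\sum_a\|b_a^t\|^2,\qquad I=\big\{t\in[m]:\ \tau_t\le4Ap/m,\ \ \|v_t\|^2\le4p/m\big\}.
$$
We have $\sum_t\tau_t\le Ap$ and $\sum_t\|v_t\|^2\le p$. So each of the two conditions fails for at most $m/4$ indices, and $n:=|I|\ge m/2$.

For each ordered pair $(a,a')$ define $q_{aa'}=(\langle b_a^t,b_{a'}^t\rangle)_{t\in I}\in\R^I$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{e:frobenius}
\sum_{a,a'}\|q_{aa'}\|^2\le\sum_{t\in I}\tau_t^2\le\frac{4A^2p^2}{m}.
\end{equation}
Consider the closed symmetric convex sets
\begin{align*}
\mathcal K_0&=\Big\{s\in[-1,1]^I:\ \Big\|\sum_{t\in I}s_tv_tv_t^\top\Big\|_{\rm op}\le4\sqrt{p/m}\Big\},\\
\mathcal K&=\big\{s\in\mathcal K_0:\ |\langle s,q_{aa'}\rangle|\le p/m\ \mbox{ for all }a,a'\big\}.
\end{align*}
Lemma \ref{l:gauss} gives $\P[G\in\mathcal K_0]\ge e^{-3n}$ and $\P[|\langle G,q\rangle|\le\eta]\ge\exp(-2\|q\|^2/\eta^2)$. Applying \eqref{e:sidak} repeatedly and then \eqref{e:frobenius}, we obtain
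$$
\P[G\in\mathcal K]\ge e^{-3n}\exp\Big(-\frac{2m^2}{p^2}\sum_{a,a'}\|q_{aa'}\|^2\Big)\ge e^{-3n-8A^2m}\ge e^{-\alpha n},
$$
where $\alpha=3+16A^2$.

The subspace $V=\{s\in\R^I:\sum_{t\in I}s_tu_t=0\}$ has dimension at least $n-2p\ge3n/4$. Let $s$ be the vector given by Proposition \ref{p:coloring}. After replacing $s$ by $-s$ if necessary, at least $n/4\ge m/8$ of its coordinates equal $-1$. Set $s_t=0$ for $t\notin I$. Then (a) holds, and (c) holds with $C_0=4C(\alpha)$.

To prove (b), write $y_i-y_j=\sum_ac_ab_a$ with $\sum_a|c_a|\le\sqrt{\Gamma(i,j)}$. Then
$$
\Big|\sum_ts_t\|y_i^t-y_j^t\|^2\Big|=\Big|\sum_{a,a'}c_ac_{a'}\langle s,q_{aa'}\rangle\Big|\le C(\alpha)\,\frac pm\,\Gamma(i,j),
$$
as required.
\end{proof}

\subsection{Sparse variograms and sparse Tawn-Molchanov models}

\begin{theorem}\label{t:variogram}
Let $\Gamma_1,\dots,\Gamma_m$ be variograms on $[p]$, let $u_1,\dots,u_m\in\R^{2p}$, and let $0<\eps\le1/2$. There are weights $w_t\ge0$, at most $Cp/\eps$ of them non-zero, such that $\sum_tw_t\Gamma_t$ is an $\eps$-approximation of $\sum_t\Gamma_t$ and $\sum_tw_tu_t=\sum_tu_t$.
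\end{theorem}

\begin{proof}
Start with $w_t=1$ and put $k=16C_0p/\eps$. As long as more than $k$ weights are non-zero, apply Lemma \ref{l:thin} to the terms $w_t\Gamma_t$ and $w_tu_t$ with $w_t>0$, taking $v_t=0$. Then replace $w_t$ by $(1+s_t)w_t$. The weights stay non-negative and $\sum_tw_tu_t$ does not change.

Let $m_r>k$ be the number of non-zero weights before round $r$. Then $m_{r+1}\le\frac78m_r$, so the procedure stops. Round $r$ multiplies each value of $\sum_tw_t\Gamma_t$ by a factor in $[1-\eta_r,1+\eta_r]$, where $\eta_r=C_0p/m_r$. Summing a geometric series backwards from the last round gives
$$
\sum_r\eta_r\le8C_0p/k=\eps/2 .
$$
The product of the factors therefore lies between $1-\eps/2$ and $e^{\eps/2}\le1+\eps$.
\end{proof}

\begin{cor}\label{c:TM}
Let $X$ be a simple max-stable vector in $\R^p$ and let $0<\eps\le1/2$. Select up to $p$ of its coefficients $\lambda_X(L)$ or $\theta_X(K)$, of any orders. There is a TM-model $X^*$ with at most $Cp/\eps$ factors such that:
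\begin{itemize}
\item[(i)] $d_{X^*}$ is an $\eps$-approximation of $d_X$;
\item[(ii)] $X^*$ and $X$ have the same marginal distributions and the same selected coefficients;
\item[(iii)] $\lambda_{X^*}(L)=0$ whenever $\lambda_X(L)=0$.
\end{itemize}
In particular, \eqref{e:lambda-approx} holds if $X$ has standard marginals.
\end{cor}

\begin{proof}
Take $\beta$ from Proposition \ref{p:known}(i) and let $\Gamma_J=\beta(J)\delta_J$. Let $u_J$ list the contributions of $J$ in \eqref{e:beta} to the $p$ marginal scales and to the selected coefficients, padded with zeros. Apply Theorem \ref{t:variogram}, and let $X^*$ have coefficients $w_J\beta(J)$. All claims follow from \eqref{e:beta}.
\end{proof}

\begin{remark}
One may select $\lambda_X([p])$ and $\theta_X([p])$. Thus a worst-case scenario for simultaneous extremes, given the bivariate coefficients, can be represented by $O(p/\eps)$ shocks at the price of the perturbation \eqref{e:lambda-approx}. The construction starts from a model. It does not produce one from the matrix alone.
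\end{remark}

\begin{remark}
For $1\le q\le2$ and real numbers $a_i$, the function $|a_i-a_j|^q$ is a variogram \citep{Sch38}. Theorem \ref{t:variogram} therefore reduces any $p$ points in $\ell_q^m$ to $O(p/\eps)$ of their own coordinates, suitably rescaled, while keeping all distances within a factor $1\pm\eps$. For $q=1$, take $u_t$ to contain the loadings $(a_{it})_{i\le p}$. Then any max-linear model can be thinned to $O(p/\eps)$ of its own factors without changing its marginals.
\end{remark}

\section{Approximate rigidity and lower bounds}\label{sec:lower}

A metric is rigid if its cut-decomposition is essentially unique \citep{DL97}. Line metrics are rigid \citep{JNS23}, but their cuts are nested and fit into a single coordinate. We now construct metrics which force many cuts to appear in every $\eps$-approximation, and which also prevent these cuts from sharing coordinates.

\subsection{A chain of grids}

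Fix integers $n\ge1$ and $h\ge0$, and put $N=2^h$. The \emph{dyadic intervals} are $[N]$ and the sets obtained from it by repeated halving. Our points are the following subsets of $[N]\times[n]\times[n]$:
\begin{itemize}
\item the \emph{chain} $P_b=[b]\times[n]\times[n]$ for $0\le b\le N$, where $P_0=\emptyset$;
\item for $b\in[N]$ and $i,j\in[n]$, the \emph{rows} and \emph{columns} of block $b$,
$$
R_{b,i}=P_{b-1}\cup(\{b\}\times\{i\}\times[n]),\qquad S_{b,j}=P_{b-1}\cup(\{b\}\times[n]\times\{j\});
$$
\item for each dyadic interval $I=\{a+1,\dots,a+2l\}$ with $l\ge1$, the \emph{detour}
$$
D_I=P_a\cup(P_{a+2l}\setminus P_{a+l}).
$$
\end{itemize}
There are $2N(n+1)$ points, counted with repetitions. Let $d$ be the size of the symmetric difference, which is an $\ell_1$-embeddable semi-metric.

\begin{theorem}\label{t:lower}
Let $\eps n\le1/70$, and let $d'$ be an $\eps$-approximation of $d$.
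\begin{itemize}
\item[(i)] If $d'$ is a non-negative combination of $k$ cut semi-metrics, then $k\ge Nn^2/5$.
\item[(ii)] If $d'$ embeds isometrically into $\ell_1^k$, then
$$
k\sum_{0\le i\le12\eps h}\binom hi\ge\frac{Nn^2}5 .
$$
\end{itemize}
\end{theorem}

In both cases $d'(x,y)=\sum_{t=1}^k|F_t(x)-F_t(y)|$ for some real functions $F_t$. We fix these functions and write
$$
V_t(b)=|F_t(P_b)-F_t(P_{b-1})|,\qquad V_t(I)=\sum_{b\in I}V_t(b).
$$
The distance $d$ is additive along the chain. Hence every interval $I=\{a+1,\dots,a'\}$ satisfies
\begin{equation}\label{e:excess}
\sum_{t=1}^k\big(V_t(I)-|F_t(P_{a'})-F_t(P_a)|\big)\le2\eps|I|n^2,
\end{equation}
and all terms in this sum are non-negative.

\subsection{Blocks and coordinates}

The first lemma says that each block needs order $n^2$ coordinates.

\begin{lemma}\label{l:grid}
For each $b\in[N]$ we have $\sum_{t=1}^k\min\{V_t(b),2\}\ge0.9\,n^2$.
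\end{lemma}

\begin{proof}
Call $(t,u)\in[k]\times\R$ a \emph{threshold}. It \emph{separates} $x$ from $y$ if exactly one of $F_t(x)$ and $F_t(y)$ exceeds $u$. Let $\mu$ be the product of counting measure and Lebesgue measure. Then $d'(x,y)$ is the $\mu$-measure of the thresholds separating $x$ from $y$.

Fix $b$, write $R_i=R_{b,i}$ and $S_j=S_{b,j}$, and let $\Sep(x)$ be the set of thresholds separating $x$ from $P_{b-1}$. Then
\begin{align*}
2\mu(\Sep(x)\cap\Sep(y))&=d'(x,P_{b-1})+d'(y,P_{b-1})-d'(x,y),\\
2\mu(\Sep(x)\setminus\Sep(y))&=d'(x,P_{b-1})+d'(x,y)-d'(y,P_{b-1}).
\end{align*}
In the metric $d$, rows and columns have distance $n$ from $P_{b-1}$ and $n^2-n$ from $P_b$. Two rows, or two columns, have distance $2n$. A row and a column have distance $2n-2$. It follows that
\begin{align}
|\mu(\Sep(R_i)\cap\Sep(S_j))-1|&\le2\eps n,\label{e:rc}\\
\mu(\Sep(R_i)\cap\Sep(R_{i'})),\ \ \mu(\Sep(S_i)\cap\Sep(S_{i'}))&\le2\eps n\qquad(i\ne i'),\label{e:rr}\\
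\mu(\Sep(R_i)\setminus\Sep(P_b))&\le\eps n^2.\label{e:rp}
\end{align}

For a given threshold, let $r$ and $s$ be the numbers of rows and of columns which it separates from $P_{b-1}$. All non-negative integers $r,s$ satisfy
$$
rs\le1_{\{r=s=1\}}+r(r-1)+s(s-1).
$$
Indeed, this is clear if $\min\{r,s\}\le1$, and otherwise $rs\le(r^2+s^2)/2\le r(r-1)+s(s-1)$. Integrating and using \eqref{e:rc} and \eqref{e:rr}, we get $\mu(r=s=1)\ge n^2(1-6\eps n)$. By \eqref{e:rp}, the set $\mathcal G=\{r=s=1\}\cap\Sep(P_b)$ therefore satisfies
$$
\mu(\mathcal G)\ge n^2(1-7\eps n)\ge0.9\,n^2 .
$$

It remains to show that $\mathcal G_t=\{u:(t,u)\in\mathcal G\}$ has length at most $\min\{V_t(b),2\}$. All $u\in\mathcal G_t$ lie between $F_t(P_{b-1})$ and $F_t(P_b)$, which gives the bound $V_t(b)$. In particular they lie on the same side of $F_t(P_{b-1})$, so the sets of points which they separate from $P_{b-1}$ are nested. Each of these sets contains exactly one row and one column. So they all contain the same row and the same column. By \eqref{e:rc}, the length of $\mathcal G_t$ is at most $1+2\eps n\le2$.
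\end{proof}

The second lemma says that a coordinate can rarely serve both halves of a dyadic interval.

\begin{lemma}\label{l:detour}
If the dyadic interval $I$ has halves $I'$ and $I''$, then
$$
\sum_{t=1}^k\min\{V_t(I'),V_t(I'')\}\le6\eps|I|n^2 .
$$
\end{lemma}

\begin{proof}
Let $I=\{a+1,\dots,a+2l\}$ and $(x_1,x_2,x_3,x_4)=(P_a,P_{a+l},P_{a+2l},D_I)$. In the metric $d$ these points form a four-cycle with sides $ln^2$ and diagonals $2ln^2$. Put $\Delta_t^{ij}=|F_t(x_i)-F_t(x_j)|$ and
$$
Q_t=\Delta_t^{12}+\Delta_t^{23}+\Delta_t^{34}+\Delta_t^{41}-\Delta_t^{13}-\Delta_t^{24}.
$$
Then $\sum_tQ_t\le8\eps ln^2$. We claim that
\begin{equation}\label{e:square}
\min\{\Delta_t^{12},\Delta_t^{23}\}\le Q_t .
\end{equation}
To see this, write $Q_t$ as the integral over $u$ of the number of sides minus the number of diagonals separated by $(t,u)$. The integrand is $0$ for the trivial partition and for the two partitions
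$$
\{x_1,x_4\}\,|\,\{x_2,x_3\}\qquad\mbox{and}\qquad\{x_1,x_2\}\,|\,\{x_3,x_4\}.
$$
It is at least $1$ for every other partition. The level sets of $F_t$ are nested, so the two displayed partitions cannot both occur. If the first does not occur, every threshold separating $x_1$ from $x_2$ contributes at least $1$, and $\Delta_t^{12}\le Q_t$. If the second does not occur, then likewise $\Delta_t^{23}\le Q_t$. This proves \eqref{e:square}.

Consequently,
$$
\min\{V_t(I'),V_t(I'')\}\le Q_t+(V_t(I')-\Delta_t^{12})+(V_t(I'')-\Delta_t^{23}).
$$
Summing over $t$ and using \eqref{e:excess} gives the bound $12\eps ln^2=6\eps|I|n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Give the pair $(t,b)$ the mass $g_t(b)=\min\{V_t(b),2\}$. By Lemma \ref{l:grid}, the total mass is at least $0.9Nn^2$.

\emph{Part (i):} Here each $F_t$ can be chosen to take only the values $0$ and some $\beta_t$. If $V_t(b)>0$ for at least two blocks $b$, then $V_t([N])\ge2\beta_t$, and hence
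$$
V_t([N])\le2\big(V_t([N])-|F_t(P_N)-F_t(P_0)|\big).
$$
By \eqref{e:excess}, such $t$ carry mass at most $4\eps Nn^2\le0.1Nn^2$ in total. Every other $t$ carries mass at most $2$. Thus $2k\ge0.8Nn^2$.

\emph{Part (ii):} Fix $t$. In each dyadic interval of length at least two, call the half with the smaller value of $V_t$ \emph{light}, breaking ties arbitrarily. Let $e_t(b)$ be the number of light intervals containing $b$. Exactly $\binom hi$ blocks have $e_t(b)=i$.

The sum $\sum_bV_t(b)e_t(b)$ equals the sum of $V_t$ over all light intervals. Applying Lemma \ref{l:detour} on each of the $h$ levels, we obtain
$$
\sum_{t,b}g_t(b)e_t(b)\le\sum_{t,b}V_t(b)e_t(b)\le6\eps hNn^2 .
$$
Hence the pairs with $e_t(b)>12\eps h$ have total mass at most $Nn^2/2$. The remaining pairs have total mass at least $0.4Nn^2$, and each has mass at most $2$. Their number is $k\sum_{i\le12\eps h}\binom hi$, which proves the claim.
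\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof-main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Theorem \ref{t:variogram}, applied to a cut-decomposition, gives $\kcut(p,\eps)\le Cp/\eps$. Carath\'eodory's theorem gives $\kcut(p,\eps)\le\binom p2$. Since $\kone\le\kcut$, all upper bounds follow.

The lower bounds are trivial for $p<4$, so let $p\ge4$. Suppose first that $\eps\le1/70$. Put
$$
n=\min\{\lfloor1/(70\eps)\rfloor,\lfloor p/4\rfloor\},
$$
and let $N=2^h$ be the largest power of two with $4nN\le p$. The chain of grids has $2N(n+1)\le p$ points, and we add further points arbitrarily to reach $p$. We have
$$
Nn^2\ge pn/8\ge cM\qquad\mbox{and}\qquad h\le\log_2p .
$$
Part (i) now follows from Theorem \ref{t:lower}(i). Under the assumption of part (ii), we have $12\eps h<1$, so the sum in Theorem \ref{t:lower}(ii) equals $1$. In general this sum is at most $2^{hH(12\eps)}\le p^{H(12\eps)}$, because $12\eps\le1/2$. This gives part (iii).

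It remains to prove part (i) for $1/70<\eps\le1/2$. Take the line metric $d(i,j)=|i-j|$. Every non-trivial cut separates two consecutive points, so its weight in an $\eps$-approximation $d'$ is at most $3/2$. Since $d'(1,p)\ge(p-1)/2$, at least $(p-1)/3$ cuts are needed.
\end{proof}

\begin{remark}
Part (iii) shows that $\kone(p,\eps)=p^{-o(1)}\min\{p^2,p/\eps\}$ whenever $p\to\infty$ and $\eps\to0$, at any relative speed. For fixed $\eps$ our two bounds on $\kone$ differ by a power of $p$, and we do not claim that either is sharp.
\end{remark}

\section{Sparse H\"usler-Reiss graphical models}\label{sec:HR}

Graphical models are a second route to parsimony. A H\"usler-Reiss distribution is parametrized by a variogram $\Gamma$. The law of each pair $(X_i,X_j)$ depends only on $\Gamma(i,j)$, and
\begin{equation}\label{e:HR}
d_X(i,j)=4\Phi\big(\sqrt{\Gamma(i,j)}/2\big)-2,
\end{equation}
where $\Phi$ is the standard normal distribution function. Let $L$ be the Laplacian of a connected graph on $[p]$ with positive edge weights, and let $L^+$ be its pseudo-inverse. The effective resistances
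$$
\Gamma_L(i,j)=(e_i-e_j)^\top L^+(e_i-e_j)
$$
form a variogram, where $e_i$ is the $i$-th unit vector. The associated H\"usler-Reiss Pareto distribution is an extremal graphical model on this graph in the sense of \cite{EH20}. These are exactly the totally positive H\"usler-Reiss models \citep{REZ23}.

In graph algorithms, a reweighted subgraph which approximately preserves $\Gamma_L$ is called a \emph{resistance sparsifier}. \cite{DKW15} conjectured that $p/\eps$ edges suffice up to logarithmic factors, and \cite{CGPSSW18} proved this. The later bounds known to us, such as that of \cite{LWZ25}, also contain a power of $\log p$. Lemma \ref{l:thin} removes it.

\begin{theorem}\label{t:HR}
Let $p\ge2$ and $0<\eps\le1/2$. Every connected weighted graph on $[p]$, with Laplacian $L$, has a connected reweighted spanning subgraph with at most $C\min\{p^2,p/\eps\}$ edges whose Laplacian $L'$ makes $\Gamma_{L'}$ an $\eps$-approximation of $\Gamma_L$. For some graphs, every such subgraph has at least $c\min\{p^2,p/\eps\}$ edges.
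\end{theorem}

\begin{proof}
As in \cite{CGPSSW18}, we combine a bound for each pair with a spectral bound. Suppose that the graph has $m>48C_0^2p/\eps$ edges. Write $L=\sum_{t\le m}c_tg_tg_t^\top$, where $c_t>0$ is the weight of edge $t$ and $g_t$ is the difference of the unit vectors of its endpoints. Put
$$
W=(L^+)^{1/2},\qquad v_t=\sqrt{c_t}\,Wg_t,\qquad z_{ij}=W(e_i-e_j).
$$
We work on the subspace orthogonal to the constant vectors, where $\sum_tv_tv_t^\top=\Id$. The functions $\Gamma_t(i,j)=\langle v_t,z_{ij}\rangle^2$ are variograms, and their sum is $\|z_{ij}\|^2=\Gamma_L(i,j)$.

Apply Lemma \ref{l:thin} with $u_t=0$. Let $B=\sum_ts_tv_tv_t^\top$, and let $L'$ have edge weights $(1+s_t)c_t$. Then $WL'W=\Id+B$ and $\|B\|_{\rm op}\le C_0\sqrt{p/m}\le1/2$. So the new graph is connected, and
$$
\Gamma_{L'}(i,j)=z_{ij}^\top(\Id+B)^{-1}z_{ij}.
$$
Since $(\Id+B)^{-1}=\Id-B+B(\Id+B)^{-1}B$, parts (b) and (c) of the lemma give
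$$
|\Gamma_{L'}(i,j)-\Gamma_L(i,j)|\le|z_{ij}^\top Bz_{ij}|+2\|B\|_{\rm op}^2\|z_{ij}\|^2\le3C_0^2\,\frac pm\,\Gamma_L(i,j).
$$
The new graph has at most $7m/8$ edges. Repeat this step until at most $48C_0^2p/\eps$ edges remain. The relative errors add up to at most $\eps/2$, and we conclude as in the proof of Theorem \ref{t:variogram}. The bound $p^2$ is trivial. The lower bound is proved in Appendix \ref{sec:app}.
\end{proof}

\begin{remark}
The right-hand side of \eqref{e:HR} is an increasing concave function of $\Gamma(i,j)$ which vanishes at $0$. Hence the sparse H\"usler-Reiss model of Theorem \ref{t:HR} also satisfies \eqref{e:lambda-approx}.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem[Andoni et al.(2011)]{ACNN11}
Andoni, A., Charikar, M., Neiman, O. and Nguyen, H. L. (2011). Near linear lower bound for dimension reduction in $\ell_1$. \emph{Proc. FOCS 2011}.

\bibitem[Andoni et al.(2016)]{ACKQWZ16}
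Andoni, A., Chen, J., Krauthgamer, R., Qin, B., Woodruff, D. P. and Zhang, Q. (2016). On sketching quadratic forms. \emph{Proc. ITCS 2016}.

\bibitem[Ball(1990)]{Ball90}
Ball, K. (1990). Isometric embedding in $l_p$-spaces. \emph{European J. Combin.} 11.

\bibitem[Batson et al.(2012)]{BSS12}
Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41.

\bibitem[Brinkman and Charikar(2005)]{BC05}
Brinkman, B. and Charikar, M. (2005). On the impossibility of dimension reduction in $\ell_1$. \emph{J. ACM} 52.

\bibitem[Chu et al.(2018)]{CGPSSW18}
Chu, T., Gao, Y., Peng, R., Sachdeva, S., Sawlani, S. and Wang, J. (2018). Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. \emph{Proc. FOCS 2018}.

\bibitem[Deza and Laurent(1997)]{DL97}
Deza, M. M. and Laurent, M. (1997). \emph{Geometry of Cuts and Metrics}. Springer.

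\bibitem[Dinitz et al.(2015)]{DKW15}
Dinitz, M., Krauthgamer, R. and Wagner, T. (2015). Towards resistance sparsifiers. \emph{Proc. APPROX/RANDOM 2015}.

\bibitem[Engelke and Hitz(2020)]{EH20}
Engelke, S. and Hitz, A. S. (2020). Graphical models for extremes. \emph{J. R. Stat. Soc. B} 82.

\bibitem[Engelke and Ivanovs(2021)]{EI21}
Engelke, S. and Ivanovs, J. (2021). Sparse structures for multivariate extremes. \emph{Annu. Rev. Stat. Appl.} 8.

\bibitem[Fiebig et al.(2017)]{FSS17}
Fiebig, U.-R., Strokorb, K. and Schlather, M. (2017). The realization problem for tail correlation functions. \emph{Extremes} 20.

\bibitem[Jain(2026)]{Jain26}
Jain, V. (2026). The sharp dimension bound in the Johnson-Lindenstrauss lemma. arXiv:2608.13782.

\bibitem[Jambulapati et al.(2024)]{JRT24}
Jambulapati, A., Reis, V. and Tian, K. (2024). Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{Proc. SODA 2024}.

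\bibitem[Jan{\ss}en et al.(2023)]{JNS23}
Jan{\ss}en, A., Neblung, S. and Stoev, S. (2023). Tail-dependence, exceedance sets, and metric embeddings. \emph{Extremes} 26. Section numbers refer to the arXiv version of December 2022.

\bibitem[Khatri(1967)]{Kha67}
Khatri, C. G. (1967). On certain inequalities for normal distributions and their applications to simultaneous confidence bounds. \emph{Ann. Math. Statist.} 38.

\bibitem[Kyng et al.(2020)]{KLS20}
Kyng, R., Luh, K. and Song, Z. (2020). Four deviations suffice for rank 1 matrices. \emph{Adv. Math.} 375.

\bibitem[Larsen and Nelson(2017)]{LN17}
Larsen, K. G. and Nelson, J. (2017). Optimality of the Johnson-Lindenstrauss lemma. \emph{Proc. FOCS 2017}.

\bibitem[Lau et al.(2025)]{LWZ25}
Lau, L. C., Wang, R. and Zhou, H. (2025). Spectral sparsification by deterministic discrepancy walk. \emph{Proc. SOSA 2025}.

\bibitem[Linial(2002)]{Lin02}
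Linial, N. (2002). Finite metric spaces: combinatorics, geometry and algorithms. \emph{Proc. ICM 2002}. arXiv:math/0304466.

\bibitem[Naor(2018)]{Naor18}
Naor, A. (2018). Metric dimension reduction: a snapshot of the Ribe program. \emph{Proc. ICM 2018}. arXiv:1809.02376.

\bibitem[Newman and Rabinovich(2013)]{NR13}
Newman, I. and Rabinovich, Y. (2013). On multiplicative $\lambda$-approximations and some geometric applications. \emph{SIAM J. Comput.} 42.

\bibitem[OpenAI(2026)]{OAI26}
OpenAI (2026). Subpolynomial dimension reduction in $L_p$. Preprint, github.com/openai/math.

\bibitem[Regev(2013)]{Reg13}
Regev, O. (2013). Entropy-based bounds on dimension reduction in $L_1$. \emph{Israel J. Math.} 195.

\bibitem[Reis and Rothvoss(2020)]{RR20}
Reis, V. and Rothvoss, T. (2020). Linear size sparsifier and the geometry of the operator norm ball. \emph{Proc. SODA 2020}.

\bibitem[Reis and Rothvoss(2023)]{RR23}
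Reis, V. and Rothvoss, T. (2023). Vector balancing in Lebesgue spaces. \emph{Random Structures Algorithms} 62.

\bibitem[Reis and Rothvoss(2026)]{RR26}
Reis, V. and Rothvoss, T. (2026). Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147.

\bibitem[R\"ottger et al.(2023)]{REZ23}
R\"ottger, F., Engelke, S. and Zwiernik, P. (2023). Total positivity in multivariate extremes. \emph{Ann. Statist.} 51.

\bibitem[Schechtman(1987)]{Sch87}
Schechtman, G. (1987). More on embedding subspaces of $L_p$ in $l_r^n$. \emph{Compositio Math.} 61.

\bibitem[Schlather and Tawn(2002)]{ST02}
Schlather, M. and Tawn, J. (2002). Inequalities for the extremal coefficients of multivariate extreme value distributions. \emph{Extremes} 5.

\bibitem[Schoenberg(1938)]{Sch38}
Schoenberg, I. J. (1938). Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44.

\bibitem[\v{S}id\'ak(1967)]{Sid67}
\v{S}id\'ak, Z. (1967). Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62.

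\bibitem[Spencer(1985)]{Spe85}
Spencer, J. (1985). Six standard deviations suffice. \emph{Trans. Amer. Math. Soc.} 289.

\bibitem[Talagrand(1990)]{Tal90}
Talagrand, M. (1990). Embedding subspaces of $L_1$ into $l_1^N$. \emph{Proc. Amer. Math. Soc.} 108.

\bibitem[Thorup and Zwick(2005)]{TZ05}
Thorup, M. and Zwick, U. (2005). Approximate distance oracles. \emph{J. ACM} 52.

\end{thebibliography}

\appendix
\section{Auxiliary estimates and remaining proofs}\label{sec:app}

\subsection{Gaussian estimates for Section \ref{sec:upper}}

Estimates like part (ii) below appear in \cite{RR20} and \cite{JRT24}. We derive it from the following theorem of \cite{KLS20}. If $\xi_t$ are independent real random variables with finite supports and $v_t$ are vectors, then with positive probability
\begin{equation}\label{e:KLS}
\Big\|\sum_t(\xi_t-\E\xi_t)v_tv_t^\top\Big\|_{\rm op}\le4\,\Big\|\sum_t{\rm Var}(\xi_t)(v_tv_t^\top)^2\Big\|_{\rm op}^{1/2}.
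\end{equation}
For Theorem \ref{t:main} only the case $v_t=0$ is needed.

\begin{lemma}\label{l:gauss}
Let $G$ be a standard Gaussian vector in $\R^n$.
\begin{itemize}
\item[(i)] For $q\in\R^n$ and $\eta>0$, we have $\P[|\langle G,q\rangle|\le\eta]\ge\exp(-2\|q\|^2/\eta^2)$.
\item[(ii)] Suppose that $\|\sum_{t\le n}v_tv_t^\top\|_{\rm op}\le1$ and $\|v_t\|^2\le\delta$ for all $t$. Then the set
$$
\mathcal K_0=\Big\{s\in[-1,1]^n:\ \Big\|\sum_ts_tv_tv_t^\top\Big\|_{\rm op}\le2\sqrt\delta\Big\}
$$
satisfies $\P[G\in\mathcal K_0]\ge e^{-3n}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Part (i):} We must show $\P[|G_1|\le x]\ge\exp(-2/x^2)$ for $x>0$. If $x\ge\sqrt2$, Chebyshev's inequality gives $\P[|G_1|\le x]\ge1-x^{-2}\ge\exp(-2/x^2)$. If $x<\sqrt2$, we bound the density from below and use $ue^{-u}\le1/e$ with $u=2/x^2$:
$$
\P[|G_1|\le x]\ge\frac{2x}{e\sqrt{2\pi}}\ge\frac{x^2}{2e}\ge\exp(-2/x^2).
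$$

\emph{Part (ii):} Given $x\in[0,1]^n$, apply \eqref{e:KLS} to Bernoulli variables with means $x_t$. Their variances are at most $1/4$, so the right-hand side is at most $2\sqrt\delta$. Thus $x\in\xi+\mathcal K_0$ for some $\xi\in\{0,1\}^n$. So $2^n$ translates of $\mathcal K_0$ cover $[0,1]^n$, and $\mathcal K_0$ has volume at least $2^{-n}$. The density of $G$ on $[-1,1]^n$ is at least $(2\pi e)^{-n/2}$. The claim follows because $2\sqrt{2\pi e}\le e^3$.
\end{proof}

\subsection{The lower bound in Section \ref{sec:HR}}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:HR}]
If $\eps>1/24$, it suffices to note that a connected graph has at least $p-1$ edges. Otherwise put $n=\min\{p,\lfloor1/(12\eps)\rfloor\}\ge2$.

Consider first the complete graph on $n$ vertices with unit weights. Let $\Pi$ be the orthogonal projection onto the complement of the constant vectors. Then $L=n\Pi$, and $\Gamma_L(i,j)=2/n$ for $i\ne j$. Suppose that $\Gamma_{L'}$ is an $\eps$-approximation of $\Gamma_L$. From $(L')^+=-\frac12\Pi\Gamma_{L'}\Pi$ we get
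$$
(L')^+=\frac1n(\Pi+B),\qquad B=-\frac n2\,\Pi(\Gamma_{L'}-\Gamma_L)\Pi .
$$
Each row of $\Pi$ has $\ell_1$-norm at most $2$, so the entries of $B$ are at most $4\eps\le1/(3n)$ in absolute value. Those of $B^r$ are therefore at most $3^{-r}/n$, and
$$
L'=n\Big(\Pi+\sum_{r\ge1}(-B)^r\Big).
$$
Every off-diagonal entry of $L'$ is thus at most $-1+\sum_{r\ge1}3^{-r}=-1/2$. So no edge can be removed.

Now take $\lfloor(p-1)/(n-1)\rfloor$ such cliques sharing one vertex, and attach the remaining vertices to that vertex by single edges. In any connected spanning subgraph, the resistances within a clique depend only on the edges of that clique. Hence all clique edges must be kept. There are at least $(p-1)n/4\ge c\min\{p^2,p/\eps\}$ of them.
\end{proof}

\end{document}
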